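# Poisson structures on Fano manifolds vanish along a curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every holomorphic Poisson structure on a Fano manifold vanishes along a curve. This settles the zero-locus case of Bondal's conjecture in all dimensions; it was known up to dimension five. We also settle the zero-locus case of Beauville's generalization to all projective manifolds. For the higher degeneracy loci of a Fano manifold we prove $\dim D_{2k}\ge k+1$. Combined with earlier work, this gives Bondal's full conjecture up to dimension seven.

## 1. Introduction

Let $X$ be a connected complex projective manifold of dimension $n\ge1$, and let $\sigma\in H^0(X,\wedge^2T_X)$ be a Poisson structure. Put
$$D_{2k}=\{x\in X:\operatorname{rank}\sigma_x\le 2k\}.$$
Thus $D_0$ is the zero set of $\sigma$. The dimension of an algebraic set is the largest dimension of a component, and $\dim\emptyset=-1$.

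**Bondal's conjecture** [Bon]. If $X$ is Fano and $0\le 2k<n$, then $\dim D_{2k}\ge 2k+1$. In particular, $\sigma$ vanishes along a curve.

Beauville [Bea, Conjecture 5] proposed a version for all projective manifolds. Its zero-locus case says that $D_0$, if non-empty, contains a curve.

### Previous results

For Fano manifolds, Bondal's bound was known in the following cases.

1. For $D_{2r-2}$, where $2r$ is the generic rank (Polishchuk [Pol], Beauville [Bea]).
2. For $D_{n-2}$ and $D_{n-4}$, when $n$ is even (Gualtieri–Pym [GP]).
3. For $D_{n-5}$, when $n\ge5$ is odd (Druel–Pereira–Pym–Touzet [DPPT, Theorem 1.2], June 2026).

These give the conjecture for $n\le5$. Aza [Aza] showed that if $D_{2k-2}\ne D_{2k}$, then at least one of these two loci satisfies the bound. Druel [Dru] proved special cases of Beauville's conjecture. To my knowledge, even the non-emptiness of $D_0$ was open for Fano manifolds of dimension at least six.

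### New results

A *Poisson subvariety* is a reduced closed algebraic subset that is a union of symplectic leaves. Consider the condition
$$\langle\eta,\sigma\rangle=0\quad\text{for every }\eta\in H^0(X,\Omega^2_X).\tag{H}$$
It holds on Fano manifolds, which have no non-zero holomorphic $2$-forms. It also holds whenever $\sigma$ has a zero, because $\langle\eta,\sigma\rangle$ is constant.

**Theorem A.** *Assume (H). For every Poisson subvariety $Y\subset X$ and every $k\ge0$,*
$$\dim(Y\cap D_{2k})\ \ge\ \min(k+1,\dim Y).$$

Taking $Y=X$ gives the next two statements.

**Corollary B.** *Every Poisson structure on a Fano manifold vanishes along a curve. Moreover, $\dim D_{2k}\ge k+1$ whenever $2k<n$.*

**Corollary C.** *On any connected projective manifold of positive dimension, exactly one of the following holds:*

- *some holomorphic $2$-form pairs non-trivially with $\sigma$, and $\sigma$ has no zero;*
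- *$\sigma$ vanishes along a curve.*

**Corollary D.** *Bondal's conjecture holds for all Fano manifolds of dimension at most seven.*

*Proof.* For $n=6$, result 2 covers $D_4$ and $D_2$. For $n=7$, we have $D_6=X$; either $D_4=X$ or result 1 covers $D_4$; and result 3 covers $D_2$. Corollary B covers $D_0$. ∎

For $k\ge1$ our bound is weaker than Bondal's. We do not prove the full conjecture in dimension eight or more.

### Method and credits

One step resembles the functoriality idea of Corrêa and Suwa [CS]: a class localized by Bott vanishing [BB] can be pulled back along a holomorphic map, together with its localization, by pulling back the forms that define it. We localize a power of the polarization. We pull its localization back along all the projections of a fibre product, and Bott vanishing kills the product of the pull-backs (§§3–4). Our representative vanishes near the singular set, so the Tor-independence required in [CS] is not needed.

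This proves the theorem when the symplectic leaves contain large algebraic subvarieties. Otherwise we pull the same localization back to a single leaf and contradict it with $L^2$ estimates (§§5–6). That part adapts four known ideas:

- the dimension count for transcendental leaves of Bost [Bost] and Bogomolov–McQuillan [BM];
- the Angehrn–Siu method of cutting down non-integrability loci [AS];
- the Hölder argument in the $L^{2/m}$ extension theorem of Berndtsson–Păun [BP];
- Demailly's integration by parts for twisted holomorphic forms [Dem2].

Related cohomological obstructions appear in [EK] and [DPPT]. They assume an algebraic leaf or a closed positive current directed by the foliation. We assume neither.

## 2. Set-up

Fix a very ample line bundle $L$ on $X$ with its Fubini–Study metric. Let $\theta$ be the curvature form, normalized so that $i\partial\bar\partial\log|u|^2=-m\theta$ away from the zeros of a section $u$ of $L^m$. Norms of tensors are taken with respect to $\theta$.

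The contraction $\iota_\sigma$ lowers the holomorphic degree of a form by two and commutes with $\bar\partial$. If $E$ is a $2k$-dimensional vector space and $\sigma\in\wedge^2E$ is non-degenerate, the linear Lefschetz theorem says that
$$\iota_\sigma^{\,l}:\wedge^{k+l}E^*\longrightarrow\wedge^{k-l}E^*\quad\text{is an isomorphism for }0\le l\le k.\tag{1}$$

### Quoted results

Besides resolution of singularities and flattening, we use the following.

**(Q1)** ([Pol], [GP, §3].) A reduced subvariety is Poisson if and only if its ideal $I$ satisfies $\{I,\mathcal O_X\}\subset I$. The loci $D_{2k}$ are Poisson. So are intersections, irreducible components and singular loci of Poisson subvarieties.

The Zariski closure of a leaf is also Poisson: if a function $u$ vanishes on the leaf, so does every $\{u,v\}$.

**(Q2)** (The algebraic part of a foliation; see [LPT, §2].) Every foliation on a projective variety is the pull-back of a *purely transcendental* foliation $\mathcal H$ under a dominant rational map with irreducible general fibre. Purely transcendental means that no positive-dimensional algebraic subvariety tangent to $\mathcal H$ passes through a very general point.

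**(Q3)** (Campana–Păun [CP]; see also [BM].) If the canonical class of a foliation on a projective manifold is not pseudo-effective, then a rational curve tangent to the foliation passes through a general point.

**(Q4)** (Hörmander–Demailly [Dem1, Ch. VIII, Theorem 6.1].) Let $(\Sigma,\omega)$ be a Kähler manifold of dimension $h$ that admits some complete Kähler metric. Let $\varphi$ be smooth with $i\partial\bar\partial\varphi\ge\omega$. For every $\bar\partial$-closed $(h,1)$-form $v$ with $\int|v|_\omega^2e^{-\varphi}dV_\omega<\infty$, there is a solution of $\bar\partial u=v$ with
$$\int i^{h^2}u\wedge\bar u\,e^{-\varphi}\le\int|v|_\omega^2e^{-\varphi}dV_\omega .$$
By taking weak limits, this also holds when $\varphi$ is a decreasing limit of such functions.

We also use the elementary fact that the leaves of a regular foliation on a complete Riemannian manifold are complete. Leaves always carry their manifold topology.

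### Reduction to a minimal subvariety

**Theorem 2.1.** *Assume (H). If $Y$ is an irreducible Poisson subvariety on which $\sigma$ has generic rank $2k>0$, then $\dim(Y\cap D_{2k-2})\ge k$.*

*Proof of Theorem A from Theorem 2.1.* We use induction on $\dim Y$, and may assume that $Y$ is irreducible. If $Y\subset D_{2k}$, there is nothing to prove. Otherwise $Y$ has generic rank $2l\ge 2k+2$. Then $Y\cap D_{2l-2}$ is a proper Poisson subvariety of $Y$ of dimension at least $l\ge k+1$, and the induction hypothesis applies to it. ∎

The rest of the paper proves Theorem 2.1 by contradiction. Fix $k\ge1$, and let $Y$ be a counterexample of minimal dimension. Put
$$B=Y\cap D_{2k-2},\qquad U=Y\setminus B,\qquad\text{so that }\dim B\le k-1 .$$
By minimality, every proper Poisson subvariety of $Y$ lies in $B$. By (Q1), it follows that:

- $U$ is smooth;
- $\sigma$ defines a regular foliation $\mathcal F\subset T_U$ of rank $2k$;
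- every leaf of $\mathcal F$ is Zariski dense in $Y$.

Let $q=\dim Y-2k$ be the codimension of $\mathcal F$.

Apply (Q2) and shrink the source and target. We obtain a dense Zariski open set $U^\circ\subset U$, a smooth affine variety $N$, and a smooth surjective morphism
$$f:U^\circ\to N$$
with connected fibres of some dimension $a$. We have $\mathcal F=(df)^{-1}\mathcal H$ on $U^\circ$, where $\mathcal H$ is a regular, purely transcendental foliation on $N$ of rank $h=2k-a$ and codimension $q$. We may assume that $\det\mathcal H^*$ has an algebraic generator $\nu$, and that the closures in $Y$ of the fibres of $f$ all have the same degree.

We rule out $a\ge k$ in §4 and $a<k$ in §6.

## 3. Localizing a power of the polarization

For a $(p,p')$-form $\xi$ on $X$ or $U$, let $\xi_{\mathcal F}$ be its image in the space of $(0,p')$-forms on $U$ with values in $\wedge^p\mathcal F^*$. This operation commutes with $\bar\partial$ and $\iota_\sigma$. We have $\xi_{\mathcal F}=0$ exactly when $\xi|_U$ lies in the ideal generated by the holomorphic conormal bundle of $\mathcal F$.

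**Lemma 3.1.** *There is a $(k+1,k)$-form $\beta=\beta'|_U+\beta''$, with $\beta'$ smooth on $X$ and $\beta''$ smooth and compactly supported on $U$, such that*
$$\Xi:=\theta^{k+1}|_U-\bar\partial\beta$$
*has compact support in $U$ and satisfies $\Xi_{\mathcal F}=0$.*

*Proof.* For a holomorphic $2$-form $\eta$, a computation in unitary coordinates gives
$$\iota_\sigma(\theta^2)\wedge\eta\wedge\theta^{n-2}=c_n\langle\eta,\sigma\rangle\,\theta^n,$$
where $c_n$ depends only on $n$. By hard Lefschetz, the forms $\eta\wedge\theta^{n-2}$ represent all of $H^{n,n-2}(X)$. So (H) and Serre duality show that $\iota_\sigma(\theta^2)$ is $\bar\partial$-exact. Since
$$\iota_\sigma(\theta^{k+1})=\tbinom{k+1}{2}\,\iota_\sigma(\theta^2)\wedge\theta^{k-1},$$
there is a $(k-1,k)$-form $\xi$ on $X$ with $\bar\partial\xi=\iota_\sigma(\theta^{k+1})$.

As $\dim B\le k-1$, there are $k$ hyperplane sections of $X$ with no common point on $B$. Let $V\supset B$ be the union of their complements. It is a union of $k$ Stein open sets, so $H^j(V,\Omega^p)=0$ for all $j\ge k$ and all $p$. On $V$ we can therefore solve, in turn,
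$$\theta^{k+1}=\bar\partial\beta_1,\qquad \xi-\iota_\sigma\beta_1=\bar\partial\xi_1 .$$
Choose $\chi\in C_c^\infty(V)$ equal to $1$ near $B$. Put
$$\beta'=\chi\beta_1,\qquad \xi_0=\xi-\iota_\sigma\beta'-\bar\partial(\chi\xi_1).$$
Both $\xi_0$ and $\theta^{k+1}-\bar\partial\beta'$ vanish near $B$, and
$$\bar\partial\xi_0=\iota_\sigma(\theta^{k+1}-\bar\partial\beta').$$

By (1) with $l=1$, there is a compactly supported $(k+1,k)$-form $\beta''$ on $U$ with $\iota_\sigma\beta''_{\mathcal F}=(\xi_0)_{\mathcal F}$. Then $\Xi$ has compact support and $\iota_\sigma\Xi_{\mathcal F}=0$. Applying (1) again gives $\Xi_{\mathcal F}=0$. ∎

This localization has two functorial properties.

**(F1)** Let $p:M\to Y$ be a holomorphic map from a compact complex manifold. Then $p^*\Xi$, extended by zero, is a smooth form on $M$, and it is $\bar\partial$-cohomologous to $p^*\theta^{k+1}$. Indeed, $p^*\beta'$ is smooth on $M$, and $p^*\beta''$ extends smoothly by zero.

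**(F2)** On every leaf $S$ of $\mathcal F$ we have $\theta^{k+1}=\bar\partial(\beta|_S)$, and $\beta|_S$ is bounded.

## 4. The case $a\ge k$

Let $M^\circ=U^\circ\times_N\cdots\times_NU^\circ$, with $q+1$ factors. It is smooth and connected, of dimension
$$(q+1)a+h+q=2k+q(a+1).$$
Choose a smooth projective compactification $M$ on which the projections extend to morphisms $p_0,\dots,p_q:M\to Y$. Consider
$$\mathcal I=\int_M p_0^*\theta^{2k}\wedge p_1^*\theta^{a+1}\wedge\cdots\wedge p_q^*\theta^{a+1}.$$

*The integral is positive.* The integrand is a product of semipositive $(1,1)$-forms, so it is non-negative. At a point of $M^\circ$, form a basis of the cotangent space as follows. From each factor take $a$ covectors that restrict to a basis along the fibre of $f$. Add a basis of $h+q$ covectors pulled back from $N$.

The latter covectors can be regarded as pulled back from any of the factors. Assign $h$ of them to the factor $0$, and one to each of the other factors. For each covector $\ell$ assigned to the factor $j$, we have $p_j^*\theta\ge c\,i\ell\wedge\bar\ell$ for some $c>0$. So the integrand is strictly positive on $M^\circ$, and $\mathcal I>0$.

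*The integral is zero.* Every exponent in $\mathcal I$ is at least $k+1$. By (F1) and Stokes' theorem, we may replace one factor $p_j^*\theta^{k+1}$ by $p_j^*\Xi$, for each $j$.

On $M^\circ$ the maps $f\circ p_j$ coincide. Hence all $q+1$ forms $p_j^*\Xi$ lie in the ideal generated by the same rank $q$ bundle of $1$-forms, namely the pull-back of the conormal bundle of $\mathcal H$. Their product vanishes on $M^\circ$, and by continuity on $M$. Thus $\mathcal I=0$.

This contradiction rules out $a\ge k$.

## 5. Integrable weights on a transcendental leaf

From now on $a<k$, so $h>0$. Fix a leaf $S$ of $\mathcal F$, with volume form $dV=\theta^{2k}/(2k)!$.

The set $S^\circ=S\cap U^\circ$ is the complement of a proper analytic subset of $S$, so it is connected. Since $f$ has connected fibres, $S^\circ=f^{-1}(\Sigma)$ for a leaf $\Sigma$ of $\mathcal H$. This leaf is Zariski dense in $N$. We regard functions on $\Sigma$ as functions on $S^\circ$ through $f$.

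Put $\zeta=f^*\nu$. It is a rational section of $\wedge^h\mathcal F^*$ on $U$, regular and nowhere zero on $U^\circ$. Write $|\nu|^2$ for the measure $i^{h^2}\nu\wedge\bar\nu$ on $\Sigma$. Integration along the fibres gives a constant $c>0$ such that
$$\int_S\varphi\,|\zeta|^2dV=c\int_\Sigma\varphi\,|\nu|^2\qquad\text{for all measurable }\varphi\ge0\text{ on }\Sigma.\tag{2}$$

Embed $N$ as a closed subvariety of some $\mathbb C^J$, and put $\rho=\log(1+|x|^2)$. The Euclidean metric induces a complete Kähler metric on $\Sigma$.

### 5.1. Isolated poles of small degree

By pure transcendence, there is a countable union of proper subvarieties of $N$ that contains every positive-dimensional irreducible subvariety tangent to $\mathcal H$. Call the points outside this union *good*. By Baire's theorem, good points are dense in $\Sigma$. They are also dense in any irreducible, locally closed analytic subset of $\Sigma$ that contains a good point.

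**Lemma 5.1.** *Let $\Gamma\subset\Sigma$ be a connected, locally closed submanifold of dimension $l\ge1$, and let $x\in\Gamma$ be good. There are polynomials $Q$ of degree at most $d$, not identically zero on $\Gamma$, such that $Q|_\Gamma$ vanishes at $x$ to order at least $m$, with $m/d$ arbitrarily large.*

*Proof.* The Zariski closure of $\Gamma$ has dimension at least $l+1$. Otherwise it would be tangent to $\mathcal H$ and would contain the good point $x$. So polynomials of degree at most $d$ restrict to a space of dimension at least $d^{l+1}/(l+1)!$ on $\Gamma$. Vanishing to order $m$ at $x$ imposes at most $m^l$ linear conditions. ∎

For $b>0$, let $\mathcal P_b$ be the set of functions
$$\Psi=c\log\sum_i|P_i|^2\qquad\text{with}\qquad\Psi\le b\rho+O(1)\ \text{ on }N,$$
where $c\in\mathbb Q_{>0}$ and the $P_i$ are finitely many non-zero regular functions on $N$. Up to bounded errors, functions of this shape are closed under maxima and positive rational combinations. Let $V(\Psi)\subset\Sigma$ be the analytic set of points near which $e^{-\Psi}|_\Sigma$ is not integrable.

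**Lemma 5.2.** *For every $b>0$ and every non-empty open set $O\subset\Sigma$, there is $\Psi\in\mathcal P_b$ such that $V(\Psi)$ has an isolated point in $O$.*

*Proof.* Apply Lemma 5.1 to $\Gamma=\Sigma$ and a good point $x\in O$. The function $\Psi=\frac hm\log|Q|^2$ has $x\in V(\Psi)$, and it lies in $\mathcal P_b$ with $b$ as small as we wish. So it suffices to prove the following claim and apply it at most $h$ times.

*Claim.* Suppose $\Psi\in\mathcal P_b$, and $V(\Psi)$ has dimension $l\ge1$ at a good point of $O$. Then there are $\Psi'\in\mathcal P_{2b}$ and a good point of $O\cap V(\Psi')$ at which $V(\Psi')$ has dimension less than $l$.

Moving to a nearby good point, we find an open set $O'\subset O$ such that $\Gamma=V(\Psi)\cap O'$ is a connected $l$-dimensional manifold containing good points. After shrinking $O'$, take a log resolution $\mu$ of the ideal $(P_i)$ over $O'$, with finitely many divisors $E_j$. Let $\gamma_j$ be $c$ times the order of the ideal along $E_j$, and let $k_j$ be the order of the Jacobian of $\mu$. Then
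$$V(t\Psi)\cap O'=\bigcup_{t\gamma_j\ge k_j+1}\mu(E_j).$$

Let $t_0\le1$ be the minimum of $(k_j+1)/\gamma_j$ over the divisors with $\mu(E_j)=\Gamma$, and let $E$ attain it. A divisor with smaller ratio maps to a proper analytic subset of $\Gamma$. Remove these subsets from $O'$ and $\Gamma$, and replace $\Psi$ by $t_0\Psi$. Inside $O'$ we now have
$$V((1-\varepsilon)\Psi)=\emptyset\ \ \text{for }0<\varepsilon<1,\qquad V((1+\kappa)\Psi)=\Gamma\ \ \text{for some rational }\kappa\in(0,1).\tag{3}$$

Choose a point of $E$, lying on no other $E_j$, at which $E\to\Gamma$ is a submersion and whose image $x$ is good. Apply Lemma 5.1 to $\Gamma$ and $x$, with $(l+1)d/m\le b$. For small rational $\varepsilon>0$, put
$$\Psi'=(1-\varepsilon)\Psi+\max\Big(\frac{l+1}{m}\log|Q|^2,\ \kappa\Psi\Big).$$
Up to a bounded error, $\Psi'\in\mathcal P_{2b}$. By (3), $V(\Psi')\cap O'\subset\Gamma\cap\{Q=0\}$, which has dimension less than $l$.

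It remains to show that $x\in V(\Psi')$. Take coordinates $(y,z,w)$ centred at the chosen point of $E$, such that $E=\{y=0\}$ and $\mu|_E$ is the projection to $z\in\mathbb C^l$. For some $\gamma>0$,
$$e^{\Psi\circ\mu}\asymp|y|^{2\gamma},\qquad|\operatorname{Jac}\mu|^2\asymp|y|^{2\gamma-2},\qquad|Q\circ\mu|\lesssim|z|^m+|y| .$$
With $\delta=\min\big((l+1)/m,\ \kappa\gamma\big)$, this gives
$$e^{-\Psi'\circ\mu}\,|\operatorname{Jac}\mu|^2\ \gtrsim\ \frac{|y|^{2\gamma\varepsilon-2}}{|z|^{2l+2}+|y|^{2\delta}} .$$
The integral of the right side over $\{z:|z|^{l+1}\le|y|^\delta\}$ is at least a constant times $|y|^{2\gamma\varepsilon-2-2\delta/(l+1)}$. This is not integrable near $y=0$ once $\gamma\varepsilon\le\delta/(l+1)$. ∎

A *weight* will mean a function $G=c\log|s|^2$ on $\Sigma$, where $c>0$ and $s\not\equiv0$ is holomorphic on $\Sigma$.

**Lemma 5.3.** *Let $\Phi$ be a finite sum of weights, possibly zero, and let $b>0$. There is a holomorphic function $s\not\equiv0$ on $\Sigma$ with*
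$$\int_\Sigma|s|^2e^{-\Phi-b\rho}|\nu|^2<\infty .$$

*Proof.* By Lemma 5.2, choose $\Psi\in\mathcal P_{b/2}$ such that $V(\Psi)$ has an isolated point $x$ at which $\Phi$ is finite. Let $\chi$ be a cut-off function equal to $1$ near $x$. Take its support so small that $\Phi$ is bounded there and $x$ is the only point of $V(\Psi)$ in it.

Apply (Q4) with
$$\omega=\tfrac b2\,i\partial\bar\partial\rho,\qquad \varphi=\Phi+\Psi+\tfrac b2\rho,\qquad v=\bar\partial\chi\wedge\nu .$$
The required smooth approximations of $\varphi$ are obtained by adding small constants inside the logarithms. We get a function $u$ with $\bar\partial u=\bar\partial\chi$ and $\int|u|^2e^{-\varphi}|\nu|^2<\infty$.

Near $x$, the function $u$ is holomorphic and $e^{-\varphi}$ is not integrable, so $u(x)=0$. Thus $s=\chi-u$ is holomorphic and $s(x)=1$. The estimate follows from $\varphi\le\Phi+b\rho+O(1)$. ∎

### 5.2. Making the curvature small

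Write $f=(u_1/u_0,\dots,u_J/u_0)$ with $u_i\in H^0(Y,L^{m_0})$. After multiplying all the $u_i$ by a common section and a constant, we may assume that $u_0$ vanishes on $Y\setminus U^\circ$ and that $\sum|u_i|^2\le1$. Then
$$|u_0|^2\le e^{-\rho}\le1\quad\text{on }S^\circ.\tag{4}$$
Since $\zeta$ is regular and non-zero wherever $u_0\neq0$, the Nullstellensatz gives $C_1>0$ such that
$$|u_0|^{C_1}/|\zeta|\quad\text{is locally bounded on }U.\tag{5}$$

For $\alpha>0$, we call a weight $G$

- *$\alpha$-regular* if $e^{G}|u_0|^{2\alpha}|\zeta|^2$ is locally bounded on $S$, including near $S\setminus S^\circ$;
- *$\alpha$-integrable* if $\int_\Sigma e^{G-\alpha\rho}|\nu|^2<\infty$.

Both properties persist when $\alpha$ increases.

**Lemma 5.4.** *For every rational $\varepsilon>0$ there is an $\varepsilon$-regular weight $G_0$ with $G_0\le C(\rho+1)$ for some $C>0$.*

*Proof.* By flattening and resolution, there is a smooth projective birational model $\bar N$ of $N$ with two properties:

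- the map $\bar N\to\mathbb P^J$ is a morphism;
- every prime divisor of $U$ dominates, under $f$, either $\bar N$ or a divisor of $\bar N$.

Let $A$ be the pull-back of $\mathcal O(1)$ to $\bar N$, with coordinate sections $x_0,\dots,x_J$. It is big. Let $\bar{\mathcal H}$ be the induced foliation on $\bar N$.

By (Q3), $K_{\bar{\mathcal H}}$ is pseudo-effective, so $K_{\bar{\mathcal H}}+\varepsilon A$ is big. Some multiple therefore has a non-zero section $P\,\nu^{\otimes m}x_0^{m\varepsilon}$. The function $P$ is regular on $N$, since it is regular in codimension one.

Outside a subset of codimension at least two in $U$, the map $f$ is a morphism into the locus where $\bar{\mathcal H}$ is a subbundle. There we have regular bundle maps $f^*K_{\bar{\mathcal H}}\to\wedge^h\mathcal F^*$ and $f^*A\to L^{m_0}$, the second sending $x_i$ to $u_i$. Hence $(P\circ f)\,\zeta^{\otimes m}u_0^{m\varepsilon}$ is regular there, and so on all of $U$. Take $G_0=\frac1m\log|P|^2$. ∎

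**Proposition 5.5.** *For every $\alpha>0$ there is a weight that is both $\alpha$-regular and $\alpha$-integrable.*

*Proof.* Let $\tau$ be the infimum of the numbers $\alpha$ for which such a weight exists. We show by induction that $\tau\le1/j$ for every integer $j\ge1$. We use the fact that a holomorphic section of a vector bundle on $S^\circ$ extends to $S$ if it is locally square integrable on $S$.

Lemma 5.3 gives $s\not\equiv0$ with $\int|s|^2e^{-\rho}|\nu|^2<\infty$. By (2) and (4), the section $su_0\zeta$ is square integrable, so it extends to $S$. Thus $\log|s|^2$ is $1$-regular and $1$-integrable, and $\tau\le1$.

Suppose that $\tau\le1/j$. Put $\varepsilon=1/(2j)$ and take $G_0$ from Lemma 5.4. Fix $C_2\ge C_1$ with $G_0\le C_2(\rho+1)$.

Let $0<\delta<1$ and $t=j-\delta$. Since $t/j+\delta\varepsilon<1$, we can choose $\alpha>1/j$ such that
$$b:=1-t\alpha-\delta\varepsilon>0 .$$
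Let $G$ be an $\alpha$-regular and $\alpha$-integrable weight, and put $\varphi=tG+\delta G_0+b\rho$. Lemma 5.3 gives $s\not\equiv0$ with $\int|s|^2e^{-\varphi}|\nu|^2<\infty$. Define
$$G'=\frac{\log|s|^2}{1+t},\qquad\alpha'=\frac{1+C_2\delta}{1+t}.$$

*The weight $G'$ is $\alpha'$-regular.* The function
$$e^{\varphi}|u_0|^2|\zeta|^{2j}=\big(e^G|u_0|^{2\alpha}|\zeta|^2\big)^t\,\big(e^{G_0}|u_0|^{2\varepsilon}|\zeta|^2\big)^\delta\,\big(e^\rho|u_0|^2\big)^b$$
is locally bounded on $S$. By (2), $|s|^2e^{-\varphi}|\zeta|^2$ is integrable on $S$. So $s\,u_0\,\zeta^{\otimes(j+1)}$ is locally square integrable, and it extends holomorphically to $S$. By (5), the function
$$\big(e^{G'}|u_0|^{2\alpha'}|\zeta|^2\big)^{1+t}=\big|s\,u_0\,\zeta^{\otimes(j+1)}\big|^2\,\big(|u_0|^{C_2}/|\zeta|\big)^{2\delta}$$
is then locally bounded.

*The weight $G'$ is $\alpha'$-integrable.* Since $b+t\alpha\le1$ and $G_0\le C_2(\rho+1)$, we have
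$$(1+t)(G'-\alpha'\rho)\le\big(\log|s|^2-\varphi\big)+t\,(G-\alpha\rho)+C_2 .$$
Hölder's inequality gives
$$\int e^{G'-\alpha'\rho}|\nu|^2\le e^{C_2}\Big(\int|s|^2e^{-\varphi}|\nu|^2\Big)^{\frac1{1+t}}\Big(\int e^{G-\alpha\rho}|\nu|^2\Big)^{\frac t{1+t}}<\infty .$$

Hence $\tau\le\alpha'$. The constant $C_2$ does not depend on $\delta$, so letting $\delta\to0$ gives $\tau\le1/(j+1)$. ∎

## 6. The case $a<k$

We first turn (F2) into an inequality for holomorphic forms of low degree.

**Lemma 6.1.** *Let $0\le p\le k-1$. There are constants $\varepsilon_0,C>0$ with the following property. Let $S'\subset S$ be open, let $g$ be a smooth real function on $S'$ with $i\partial\bar\partial g\ge-\varepsilon_0\theta$, and let $\lambda$ be a holomorphic $p$-form on $S'$. Then*
$$\|\chi\lambda\|\le C\,\|\partial\chi\wedge\lambda\|\tag{6}$$
*for all real $\chi\in C_c^\infty(S')$, where $\|\cdot\|^2=\int|\cdot|^2e^g\,dV$.*

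*Proof.* Put $D\lambda=\partial\lambda+\partial g\wedge\lambda$ and $\Lambda=i^{p^2}e^g\lambda\wedge\bar\lambda$. Then $\Lambda\wedge\theta^{2k-p}=(2k-p)!\,|\lambda|^2e^gdV$. Since $\lambda$ is holomorphic,
$$\bar\partial\Lambda=(-1)^p\,i^{p^2}e^g\,\lambda\wedge\overline{D\lambda},\qquad i\partial\bar\partial\Lambda=i^{(p+1)^2}e^g\,D\lambda\wedge\overline{D\lambda}+i\partial\bar\partial g\wedge\Lambda .$$
Multiply the second identity by $\chi^2\theta^{2k-p-1}/(2k-p-1)!$ and integrate by parts once. This gives
$$\|\chi D\lambda\|^2\le2\,\|\partial\chi\wedge\lambda\|\,\|\chi D\lambda\|+2k\varepsilon_0\|\chi\lambda\|^2,$$
and hence
$$\|\chi D\lambda\|\le2\,\|\partial\chi\wedge\lambda\|+\sqrt{2k\varepsilon_0}\,\|\chi\lambda\| .\tag{7}$$

On the other hand, $2k-p\ge k+1$. So (F2) and Stokes' theorem give
$$(2k-p)!\,\|\chi\lambda\|^2=\int\chi^2\Lambda\wedge\bar\partial\beta\wedge\theta^{k-p-1}=-\int\bar\partial(\chi^2\Lambda)\wedge\beta\wedge\theta^{k-p-1}.$$
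Here
$$\bar\partial(\chi^2\Lambda)=(-1)^p\,i^{p^2}e^g\,\chi\lambda\wedge\overline{(\chi D\lambda+2\,\partial\chi\wedge\lambda)} .$$
By the Cauchy–Schwarz inequality,
$$\|\chi\lambda\|\le C_0\big(\|\chi D\lambda\|+2\|\partial\chi\wedge\lambda\|\big),\tag{8}$$
where $C_0$ depends only on $k$ and $\sup|\beta|$. Choose $\varepsilon_0$ with $C_0\sqrt{2k\varepsilon_0}\le\frac12$. Then (7) and (8) give (6) with $C=8C_0$. ∎

We apply the lemma with $p=a$. By Proposition 5.5, choose a weight $G=c\log|s|^2$ that is $\alpha$-regular and $\alpha$-integrable, with $\alpha m_0\le\varepsilon_0$. On $S'=\{u_0\ne0,\ s\ne0\}\subset S^\circ$, define
$$g=G+\alpha\log|u_0|^2,\qquad\lambda=\iota_\sigma^{\,k-a}\zeta .$$
Then $i\partial\bar\partial g=-\alpha m_0\theta\ge-\varepsilon_0\theta$. Since $\zeta$ has degree $2k-a$, (1) shows that $\lambda$ is a nowhere zero holomorphic $a$-form on $S'$.

The tensor $\sigma$ is bounded on $X$, so $|\lambda|\lesssim|\zeta|$. Therefore $e^g|\lambda|^2$ is locally bounded on $S$. By (2) and (4),
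$$0<\|\lambda\|\lesssim\|\zeta\|<\infty .\tag{9}$$
We now show that (6) forces $\|\lambda\|=0$.

**Step 1: (6) holds for all real $\chi\in C_c^\infty(S)$.** A proper analytic subset has zero $W^{1,2}$-capacity. So any test function is a $W^{1,2}$-limit of test functions whose supports lie in its own support and avoid that subset. Since $e^g|\lambda|^2$ is locally bounded, (6) passes to the limit. Apply this first to $\{s=0\}$ inside $\{u_0\neq0\}$, and then to $\{u_0=0\}$ inside $S$.

**Step 2: (6) holds for all real $\chi\in C^\infty(X)$ vanishing near $B$.** Choose a complete Riemannian metric on $U$. It induces a complete metric on $S$. Hence there are $\chi'_j\in C_c^\infty(S)$, with values in $[0,1]$, that tend to $1$ pointwise and whose gradients in this metric tend to $0$ uniformly.

On the compact set $Y\cap\operatorname{supp}\chi\subset U$, this metric is comparable to $\theta$. Apply Step 1 to $\chi\chi'_j$ and let $j\to\infty$, using (9).

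**Step 3: cutting off near $B$.** If $B=\emptyset$, take $\chi=1$ in Step 2 to get $\|\lambda\|=0$.

Otherwise, choose sections $v_i$ of a power of $L$ that generate the ideal $I_B$ of $B$ in $X$. Scale them so that $\psi=\log\sum|v_i|^2\le0$. Then $i\partial\bar\partial\psi\ge-C\theta$. Because $\{I_B,\mathcal O_X\}\subset I_B$, the vector field $\sigma^\sharp(\partial\psi)$ is bounded on $X\setminus B$. Here and below, $C$ denotes constants independent of the parameter $R$.

Fix a smooth, convex, non-decreasing function $\vartheta$ on $\mathbb R$ with $\vartheta=0$ on $(-\infty,-1]$ and $\vartheta(0)=1$. For $R\ge1$ put $\chi_R=\vartheta(\psi/R)$. This function is smooth on $X$, takes values in $[0,1]$, and vanishes near $B$. As $R\to\infty$, it tends to $1$ on $X\setminus B$. Moreover,
$$i\partial\bar\partial\chi_R\ge-\frac CR\,\theta,\qquad|\sigma^\sharp(\partial\chi_R)|\le\frac CR .\tag{10}$$

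For a $(1,0)$-form $\xi$, the commutator of $\iota_\sigma$ with $\xi\wedge\cdot$ is, up to sign, contraction with $\sigma^\sharp\xi$. Applying this $k-a$ times and using (10), we get
$$|\partial\chi_R\wedge\lambda|\le C\Big(|\partial\chi_R\wedge\zeta|+\frac1R|\zeta|\Big)\quad\text{on }S'.\tag{11}$$

If $a=0$, then $\zeta$ has top degree and $\partial\chi_R\wedge\zeta=0$. If $a>0$, let $F\subset Y$ be the closure of a fibre of $f$. Stokes' theorem on the projective variety $F$, together with (10), gives
$$\int_Fi\partial\chi_R\wedge\bar\partial\chi_R\wedge\theta^{a-1}=-\int_F\chi_R\,i\partial\bar\partial\chi_R\wedge\theta^{a-1}\le\frac CR\int_F\theta^a .$$
The last integral does not depend on the fibre. By (4), $e^g\le e^{G-\alpha\rho}$. Integration along the fibres therefore gives
$$\|\partial\chi_R\wedge\zeta\|^2\le\frac CR\int_\Sigma e^{G-\alpha\rho}|\nu|^2\longrightarrow0 .$$

In both cases, (9) and (11) show that $\|\partial\chi_R\wedge\lambda\|\to0$. By dominated convergence, $\|\chi_R\lambda\|\to\|\lambda\|$. Step 2 now gives $\|\lambda\|=0$, contradicting (9).

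This rules out $a<k$. Together with §4, it proves Theorem 2.1, and hence Theorem A and Corollaries B, C and D. ∎
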